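\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rth}{\mathbb{R}^3}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Radius and curvature estimates for constant mean curvature disks via the Lawson cousin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the intrinsic radius and curvature estimates of Meeks and Tinaglia for embedded disks of nonzero constant mean curvature in $\rth$, and hence of their theorem that a complete, embedded, simply-connected surface of this kind is a round sphere. The proof compares chords of the disk with chords of its minimal cousin in the three-sphere. It does not use Colding--Minicozzi theory.

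\vspace{.3cm}
\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42.

\noindent{\it Key words and phrases:} Constant mean curvature, curvature estimates, Lawson cousin, two-point maximum principle.
\end{abstract}

\section{Introduction.}

Which complete, simply-connected surfaces of nonzero constant mean curvature can be embedded in $\rth$? By the classical theorems of Hopf~\cite{Ho} and Alexandrov~\cite{Al}, the compact ones are round spheres. Meeks and Tinaglia~\cite{MT} showed that there are no others.

\begin{theorem}\label{round}
A complete, simply-connected surface embedded in $\rth$ with nonzero constant mean curvature is compact, and hence is a round sphere.
\end{theorem}

The embedding is not assumed to be proper. The theorem comes from two intrinsic estimates, also due to them. As in~\cite{MT}, an {\em $H$-disk} is a compact disk $M$ embedded in $\rth$ with constant mean curvature $H>0$. We write $d_M$ for its intrinsic distance and $A$ for its second fundamental form.

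\begin{theorem}[Radius Estimates]\label{rest}
There is a constant $\cR$ such that $d_M(p,\partial M)<\cR/H$ at every point $p$ of every $H$-disk $M$.
\end{theorem}

\begin{theorem}[Curvature Estimates]\label{cest}
For all $\delta,\cH>0$ there is a constant $K(\delta,\cH)$ such that, on every $H$-disk $M$ with $H\geq\cH$, we have $|A|(p)\le K(\delta,\cH)$ whenever $d_M(p,\partial M)\geq\delta$.
\end{theorem}

In~\cite{MT} these estimates are deduced from the extrinsic estimates of~\cite{MT1} and the chord-arc theorem of~\cite{MT4}. The latter depends on a limit lamination theorem~\cite{MT2} and a one-sided curvature estimate~\cite{MT3}, and the series builds on the structure theory of Colding and Minicozzi for embedded minimal disks~\cite{CM1,CM2}.

We prove all three theorems without any of this work, and without any classification of minimal surfaces. (We do not treat the results of~\cite{MT} on annuli.) Apart from standard elliptic theory, and the existence and regularity of minimizers of perimeter plus a multiple of volume in $\rth$~\cite{Ma}, we quote only the following estimate~\cite{Sc,RST}.

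\begin{theorem}[Stable Surfaces]\label{stable}
There is a universal constant $C_s$ with the following property. Let $\Gamma$ be a two-sided immersed surface in $\rth$ of constant, possibly zero, mean curvature. If $\Gamma$ is stable, in the sense that $\int|A|^2\phi^2\le\int|\nabla\phi|^2$ for all compactly supported $\phi$, then $|A|\le C_s/d_\Gamma(\cdot,\partial\Gamma)$.
\end{theorem}

Here is the idea. An $H$-disk is isometric to a minimal surface in a three-sphere, its Lawson cousin~\cite{La}. Two points of the disk therefore have two chordal distances: $d$ in $\rth$, and $t$ on the cousin. On a round sphere $d=t$. Near a point which is not umbilic, there is a short chord on the mean convex side with $d<t$. A maximum principle shows that such a chord can always be moved so as to lower its ratio further. If the disk is large, the ratio eventually drops below an elementary lower bound.

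A disk with boundary has no global mean convex side, so we must find one locally at each move. After rescaling, the curvature is bounded on a ball whose radius is a power of $1/H$, and we can afford to lose powers in the local estimates. For this reason they have short proofs.

Several ingredients have precedents. Two-point maximum principles, and the use of reflected frames in them, come from Huisken~\cite{Hu}, Andrews~\cite{An}, Brendle~\cite{Br} and Andrews--Li~\cite{AL}; see~\cite{Ni} for a recent application to constant mean curvature. The quaternionic description of the cousin is that of~\cite{GKS}, and the flux is that of~\cite{KKS}. Deriving chord-arc bounds from the stability of nearby sheets is an idea of~\cite{CM2}; Aryan and McWeeney~\cite{AM} use it to obtain a polynomial bound for minimal hypersurfaces of bounded curvature, much like Corollary~\ref{arc}. Inserting a stable surface on the mean convex side follows Ros and Rosenberg~\cite{RR}. Lemma~\ref{oneside} is a weak form of the one-sided estimates of~\cite{CM1,MT3}, proved here by Carleman's method. We have not found the comparison of $d$ with $t$ in the literature.

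Section~\ref{sec:main} reduces the three theorems to a single statement, Theorem~\ref{key}. Section~\ref{sec:cousin} contains the maximum principle and Section~\ref{sec:bounded} the local estimates. Theorem~\ref{key} is proved in Section~\ref{sec:proof}.

\section{The Intrinsic Curvature and Radius Estimates.}\label{sec:main}

Throughout, $M$ is an $H$-disk, $X$ is its position vector, and $N$ is the unit normal with $\Delta X=2HN$. The {\em inner side} of a piece of $M$ is the side into which $N$ points. If $\kappa$ is the larger principal curvature, then $|A|^2=2H^2+2(\kappa-H)^2$, and the Gauss curvature is $H^2-(\kappa-H)^2$. Open intrinsic and Euclidean balls are denoted by $B(x,r)$ and $\B(x,r)$, respectively.

\begin{definition}
A point $x\in M$ is {\em $s$-regular} if $d_M(x,\partial M)>s$ and $|A|\le1/s$ on $B(x,s)$.
\end{definition}

\begin{theorem}[Almost Umbilicity]\label{key}
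There is a $\gamma>0$ such that for each $\ve\in(0,1)$ the following holds for all $R\geq R_0(\ve)$. If $H\geq R^{-1-\gamma}$ and every point of $B(p,R)$ is $1$-regular, then $\kappa(p)<H+\ve$.
\end{theorem}

We first show how the results of the Introduction follow.

\begin{proof}[Proof of Theorems~\ref{rest} and~\ref{cest}]
Scale so that $H=1$, and put $m=1+1/\gamma$ and $\varphi=\min\{1,d_M(\cdot,\partial M)\}$. We claim that
\begin{equation}\label{poly}
\varphi^m|A|\le K_0
\end{equation}
for a universal constant $K_0$. Let $p$ maximize the left side, and let $\lambda=2^m|A|(p)$. Then $|A|\le\lambda$ on $B(p,\varphi(p)/2)$. Dilate by $\lambda$, so that the mean curvature becomes $1/\lambda$, and let $R=\lambda\varphi(p)/4$. If $\lambda\varphi(p)^m$ is large, then so are $R$, $\lambda$ and
\[
R^{1+\gamma}/\lambda=4^{-1-\gamma}\bigl(\lambda\varphi(p)^m\bigr)^\gamma .
\]
Theorem~\ref{key} with $\ve=2^{-m-1}$ then gives $4^{-m}\le2\lambda^{-2}+\frac12\,4^{-m}$, which is false for large $\lambda$. This proves~\eqref{poly}.

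Next suppose that $d_M(p,\partial M)$ exceeds a large universal constant. By~\eqref{poly}, after a dilation by $K_0$ we may apply Theorem~\ref{key} with $\ve=1/(2K_0)$ at every point of the original ball $B(p,5)$. So $\kappa-1\le1/2$ on this ball, and the Gauss curvature there is at least $3/4$. By Bonnet's theorem, no geodesic of length $4$ from $p$ is minimizing. But a shortest path from $p$ to $\partial M$ begins with such a geodesic. This proves Theorem~\ref{rest}.

Finally, let $H\geq\cH$ and $d_M(p,\partial M)\geq\delta$. Then $H<\cR/\delta$, and~\eqref{poly} rescales to $|A|(p)\le K_0(\cR/\delta)\min\{1,\cH\delta\}^{-m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{round}]
A noncompact simply-connected surface is exhausted by compact disks. If it is complete, these disks contain arbitrarily large intrinsic balls, contrary to Theorem~\ref{rest}. So the surface is compact, and~\cite{Ho} applies.
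\end{proof}

\section{Chords of an $H$-disk and of its cousin.}\label{sec:cousin}

Identify $\rth$ with the imaginary quaternions, so that $vw=-v\cdot w+v\times w$. With $\mathrm{vol}$ the area form of $M$, we have
\[
d(N\times dX)=-2HN\,\mathrm{vol},\qquad d(X\times dX)=2N\,\mathrm{vol}.
\]
As $M$ is simply-connected, this has two consequences. First, every closed curve in $M$ has zero flux:
\begin{equation}\label{flux}
\oint(N+HX)\times dX=0.
\end{equation}
Second, the form $\vartheta=HN\times dX$ satisfies $d\vartheta+\vartheta\wedge\vartheta=0$, so there is a map $Y$ from $M$ to the unit quaternions with $dY=Y\vartheta$. The isometric immersion $Y/H$ is the cousin of $M$.

For a tangent vector $v$ write $v^*=N\times v$. Along a geodesic with unit velocity $v$,
\begin{equation}\label{Y}
Y'=HYv^*,\qquad Y''=-H^2Y+HY\,(dN(v)\times v).
\end{equation}
The last term vanishes if $v$ is a principal direction, and its sum over an orthonormal basis is zero. For $x,y\in M$ define
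\[
d=|x-y|,\qquad t=|Y(x)-Y(y)|/H .
\]
Then $t$ satisfies the triangle inequality, and $t\le\min\{d_M(x,y),2/H\}$.

Given orthonormal bases $v_1,v_2$ of $T_xM$ and $w_1,w_2$ of $T_yM$, consider the two curves $s\mapsto(\exp_xsv_i,\exp_ysw_i)$ in $M\times M$. Let $\partial_i$ denote the first derivative along the $i$-th curve at $s=0$, and let $\cL$ be the sum of the two second derivatives. At a local minimum of a function $F$ we have $\cL F\geq0$.

\begin{lemma}[Two-Point Inequality]\label{two}
Given $\eta,\gamma\in(0,1)$, there are $c_0,C_0>0$ such that the following holds. Let $\alpha\in[\gamma,1]$ and $G=\log d-\alpha\log t$. Suppose that $x\ne y$ satisfy
\[
d\le(1-\eta)t,\qquad (y-x)\cdot N(x)\geq0\geq(y-x)\cdot N(y),
\]
and that $|\nabla_xG|,|\nabla_yG|\le\delta\le\eta/(6d)$ at $(x,y)$. Then, for suitable bases,
\[
\cL G\le-c_0\Bigl(\frac1{t^2}+\frac Hd\Bigr)+C_0\delta^2 .
\]
\end{lemma}

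\begin{proof}
The statement is scale invariant, so let $H=1$. Then $t\le2$. Put $u=(y-x)/d$, $\lambda=d/t$ and $\nu=\sqrt{1-t^2/4}$. Write $q=\ov{Y(x)}\,Y(y)=q_0+\xi$, with $q_0$ real and $\xi$ imaginary. Then $t^2=2-2q_0$ and $|\xi|=t\nu$. By~\eqref{Y}, the derivative of $t^2/2$ in a direction $(v,w)$ is $\xi\cdot(w^*-v^*)$.

It follows that the components of $u$ tangent to $M$ at $x$ and at $y$ have length at most
\[
k:=d\,(\alpha\nu/t+\delta)\le\lambda\nu+\eta/6 .
\]
Since $1-\lambda^2\geq\eta$, we have $1-k^2\geq d^2/4+\eta/2$. The sign hypothesis now gives
\[
\mu:=\tfrac12\,u\cdot(N(x)-N(y))\geq\sqrt{1-k^2}.
\]
Choose positively oriented coordinates in which $N(x)=(0,b,a)$ and $N(y)=(0,b,-a)$, with $a>0$ and $b\geq0$. Then $\mu=au_3\le a$, and therefore
\begin{equation}\label{first}
\frac bd\le\frac{\alpha\nu}t+\delta,\qquad a^2\geq\frac\eta2,\qquad \mu-\frac d2\geq\frac\eta4 .
\end{equation}

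Take $v_1=w_1=(1,0,0)$, $v_2=(0,a,-b)$ and $w_2=(0,a,b)$. Then $v_1^*=v_2$, $v_2^*=-v_1$, $w_1^*=-w_2$ and $w_2^*=w_1$. Hence
\[
\partial_1\log d=0,\quad \partial_2\log d=\frac{2bu_3}d,\quad
\partial_1\log t=-\frac{2a\xi_2}{t^2},\quad \partial_2\log t=\frac{2\xi_1}{t^2}.
\]
From $\Delta X=2N$ we get $\frac12\cL d^2=4b^2-4\mu d$. From~\eqref{Y} we get $\cL q=-4q-2\sum v_i^*qw_i^*$, whose real part gives
\[
\tfrac12\cL t^2=4q_0+2\sum_i\bigl[\xi\cdot(v_i^*\times w_i^*)-q_0\,v_i^*\cdot w_i^*\bigr]=4q_0(1+a^2)-4ab\,\xi_1 .
\]
Consequently
\begin{multline*}
\tfrac14\cL G=\frac{b^2}{d^2}-\frac\mu d-\frac{\alpha q_0(1+a^2)}{t^2}+\frac{\alpha ab\,\xi_1}{t^2}\\
-\frac12\sum_i(\partial_i\log d)^2+\frac\alpha2\sum_i(\partial_i\log t)^2 .
\end{multline*}

We have $\partial_i\log d=\alpha\,\partial_i\log t+O(\delta)$ and $\sum(\partial_i\log t)^2\le4\nu^2/t^2$. So the second line is at most $2\alpha(1-\alpha)\nu^2/t^2+O(\delta/t)$. The case $i=2$ of the same relation shows that the fourth term equals $\mu b^2/d+O(\delta)$. Also $q_0(1+a^2)=2\nu^2-b^2-a^2t^2/2$. Combining these facts and then using~\eqref{first}, we obtain
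\begin{align*}
\tfrac14\cL G&\le(1+\alpha\lambda^2)\frac{b^2}{d^2}-\frac{2\alpha^2\nu^2}{t^2}-\frac{a^2}d\Bigl(\mu-\frac{\alpha d}2\Bigr)+O(\delta/t)\\
&\le-\frac{\gamma^2\eta\,\nu^2}{t^2}-\frac{\eta^2}{8d}+O(\delta/t+\delta^2).
\end{align*}
Finally, $1/d\geq1/4=(1-\nu^2)/t^2$, so the first two terms are at most $-c(t^{-2}+d^{-1})$. The term $O(\delta/t)$ is absorbed by the Cauchy--Schwarz inequality.
\end{proof}

We will compare $d$ with a slowly growing function of $t$, in order to keep our chords short. Fix $\eta$ and $\gamma$. Choose a smooth nonincreasing function $\alpha(t)\in[\gamma,1]$ which equals $1$ for $t\le1$, equals $\gamma$ for large $t$, and satisfies $|t\alpha'|\le c_0/16$. Define $\psi$ by $\psi(t)=t$ on $[0,1]$ and $t\psi'=\alpha\psi$. Then $\psi$ is increasing and $\psi(t)/t$ is nonincreasing, so $\psi$ is subadditive. Moreover $\psi(t)\le\min\{t,Ct^\gamma\}$. For $x\neq y$ set
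\[
\Theta(x,y)=\frac{d}{\psi(t)}\in(0,\infty],\qquad\text{so that}\qquad\Theta\geq\frac dt\geq\frac{d}{d_M(x,y)} .
\]

\begin{definition}
Let $\ov\B$ be a closed ball. An open set $W\subset\rth$ is a {\em cell} for $\ov\B$ if, near $\ov\B$, its boundary is an open subset of the interior of $M$ and $W$ lies only on the inner side of this boundary. A {\em chord} of $W$ is a pair of distinct points of $\partial W\cap\ov\B$ joined by a segment in $\ov W$.
\end{definition}

Other parts of $M$ are allowed to pass through a cell.

\begin{proposition}[Improving a Chord]\label{step}
There is a $c>0$, depending only on $\eta$ and $\gamma$, with the following property. Let $W$ be a cell for $\ov\B=\ov\B(x_0,r)$, and let $0<g\le r^{-2}$. Suppose that every chord with $\Theta\le1$ satisfies
\[
d\le r/10,\qquad t^{-2}+H/d\geq g .
\]
If $(x_0,y_0)$ is a chord with $\Theta\le1-2\eta$, then there is a chord $(x,y)$ whose open segment lies in $W$ and for which
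\[
\Theta(x,y)\le e^{-cgr^2}\,\Theta(x_0,y_0).
\]
\end{proposition}

\begin{proof}
Let $\beta=2cgr^2\le2c$, with $c$ small. Let $\omega(x,y)$ be the average of $1+\beta|z-x_0|^2/r^2$ over the points $z$ of the segment $[x,y]$. The weighted length $\omega d$ is additive when a segment is subdivided.

Let $m$ be the infimum of $\omega\Theta$ over all chords. Then
\[
m\le(1+\beta/100)\,\Theta(x_0,y_0)\le1-\eta .
\]
Since $d/d_M\to1$ near the diagonal, the minimizers form a nonempty compact set. Let $(x,y)$ be a shortest one. If an interior point of $[x,y]$ lay on $\partial W$, it would cut the chord into two shorter chords. As $\psi(t)$ satisfies the triangle inequality, both would be minimizers. So the open segment lies in $W$.

If $x$ or $y$ lies on $\partial\B$, then $\omega(x,y)\geq1+0.81\beta$. Hence $\Theta(x,y)\le e^{-\beta/2}\Theta(x_0,y_0)$, and we are done. It remains to rule out the case $x,y\in\B$.

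In this case $(x,y)$ is a local minimum of $\omega\Theta$ on all of $M\times M$. To see this, let $(x',y')$ be a nearby pair. The segment $[x',y']$ lies in $W$ except near its ends. It therefore splits into a chord and at most two very short segments with endpoints on $M$. The inequality $m\psi(t)\le\omega d$ holds on the chord by the definition of $m$. It holds on the short segments because $m<1$ and $d/d_M$ is close to $1$ there. Adding, we obtain it for $(x',y')$.

Now $\omega$ is a quadratic polynomial in $(x,y)$, and for any choice of bases
\[
|\nabla\log\omega|\le C\beta/r,\qquad \cL\log\omega\le C\beta\,(r^{-2}+H/r).
\]
So Lemma~\ref{two} applies with $\alpha=\alpha(t(x,y))$ and $\delta=C\beta/r$; its sign hypothesis holds because $[x,y]\subset\ov W$. Replacing $\alpha\log t$ by $\log\psi(t)$ changes $\cL G$ by at most $|t\alpha'|\sum(\partial_i\log t)^2\le c_0/(2t^2)$. Therefore
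\[
0\le\cL\log(\omega\Theta)\le-\frac{c_0}2\Bigl(\frac1{t^2}+\frac Hd\Bigr)+C\beta\Bigl(\frac1{r^2}+\frac Hd\Bigr).
\]
Since $\beta/r^2=2cg\le2c\,(t^{-2}+H/d)$, the right side is negative when $c$ is small. This is a contradiction.
\end{proof}

\section{$H$-disks with bounded second fundamental form.}\label{sec:bounded}

The goal of this section is Proposition~\ref{cell}, which provides the cells. We begin with some standard local facts.

An $s$-regular point $x$ lies on a graph in $M$ over the disk of radius $s/10$ in $T_xM$, with gradient at most $1/5$. We call it the {\em sheet} of $x$. Elliptic estimates give scale-invariant interior bounds on all its derivatives.

Suppose that $x$ and $y$ are $s$-regular, that $y$ is not on the sheet of $x$, and that $|x-y|\le\ve_0s$ for a small universal $\ve_0$. Since $M$ is embedded, the two sheets are nearly parallel, and they contain graphs $f_1<f_2$ over a common disk of radius $s/20$. Assume that at least one of the two normals points into the gap between the graphs. Then $v=f_2-f_1$ satisfies a uniformly elliptic equation
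\[
\div(\mathsf a\nabla v)=0\qquad\text{or}\qquad\div(\mathsf a\nabla v)=-4H,
\]
according as one or both normals point into the gap. In the second case, comparison with a paraboloid gives
\begin{equation}\label{gap}
v\geq cHs^2
\end{equation}
on the concentric disk of radius $s/40$. Hence in both cases the Harnack inequality $\sup v\le C\inf v$ holds on that disk.

When $s=1$ and $|x-y|\le w\le\ve_0$ in this situation, we call $(x,y)$ a {\em $w$-pair}.

\begin{lemma}\label{close}
There are constants $k_1$ and $L$ such that the following holds for $T\geq2$. If $(x,y)$ is a $T^{-k_1}$-pair, and all points within intrinsic distance $2LT$ of $x$ or $y$ are $1$-regular, then $x$ is $T$-regular.
\end{lemma}

\begin{proof}
Fix $L$ with $C_s/(L/4-2)\in(0,1/2)$. It suffices to find $\zeta>0$ such that the following holds for every integer $j\geq0$:
\begin{quote}
if $(x,y)$ is a $\zeta^{j+1}$-pair, and all points within intrinsic distance $2^jL$ of $x$ or $y$ are $1$-regular, then $x$ and $y$ are $2^j$-regular.
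\end{quote}
This is trivial for $j=0$. Assume it for $j$, put $s=2^j$, and let $(x,y)$ satisfy the hypothesis for $j+1$.

Follow any path of length at most $Ls/4$ from $x$, in steps of length $s/100$, and carry along a partner point on the other sheet. The partner travels at most $Ls/2$. At each step both points are $s$-regular by the induction hypothesis, so the Harnack inequality shows that their distance grows by at most a universal factor. The number of steps is bounded in terms of $L$. So if $\zeta$ is small, all these pairs are $\zeta^{j+1}$-pairs, and the process never stops early.

Rescale so that $s=1$. The other sheet is now a normal graph, with nowhere zero height $v$, over an immersed surface $P$ covering $B(x,L/4)$. (Take $P$ to consist of pairs of points, so that $v$ is single-valued.) The surface $P$ has $|A|\le1$, and its boundary is at distance $L/4$ from the base point.

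We claim that $|A|\le1/2$ on $B(x,2)$ if $\zeta$ is small enough, independently of $j$ and $M$. Otherwise take counterexamples with $\zeta\to0$. A subsequence of the surfaces $P$ converges smoothly to an immersed surface of constant mean curvature. By the Harnack inequality and~\eqref{gap}, the functions $v/v(x)$ subconverge to a positive function $v_\infty$ with $\Delta v_\infty+|A|^2v_\infty\le0$. So the limit is stable~\cite{FS}, and Theorem~\ref{stable} contradicts the choice of $L$.

Thus $x$ is $2s$-regular in the original scale. By symmetry, so is $y$.
\end{proof}

\begin{corollary}[Polynomial Chord-Arc Bound]\label{arc}
There is a constant $k_2\geq1$ with the following property. Let $\ov\B$ be a closed ball of radius $\rho\geq2$, let $z\in M\cap\ov\B$, and suppose that every point of $B(z,\rho^{k_2})$ is $1$-regular. Then the component of $M\cap\ov\B$ through $z$ lies in $B(z,\rho^{k_2})$.
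\end{corollary}

\begin{proof}
Let $T=100\rho$ and $w=T^{-k_1}$. Let $n=\lceil C(\rho/w)^3\rceil$ with $C$ large, and choose $k_2$ so that $n+2LT<\rho^{k_2}$ for all $\rho\geq2$.

If the conclusion fails, the component contains points $z_1,\dots,z_n$ with $d_M(z,z_i)=i$. By the pigeonhole principle, two of them are within Euclidean distance $w$ of each other and have normals making an acute angle. These two form a $w$-pair, so some $z_i$ is $T$-regular by Lemma~\ref{close}. The component then lies in the sheet of $z_i$ at scale $T$, and has intrinsic diameter at most $5\rho<n-1$. This is a contradiction.
\end{proof}

The {\em slope} of $M$ at a point is the tangent of the angle between its tangent plane and the horizontal plane.

\begin{lemma}[Weak One-Sided Estimate]\label{oneside}
Let $\theta\in(0,1/10]$, $h\geq h_0(\theta)$ and $H\le h^{-12}$. Let $\Sigma$ be a component of $M\cap\ov\B(0,h^8)$ which consists of $1$-regular points and lies in $\{x_3>-1\}$. Then $\Sigma\cap\B(0,h)$ has slope less than $\theta$.
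\end{lemma}

\begin{proof}
Suppose not. In this proof $c>0$ depends only on $\theta$.

Among the points $z\in\Sigma$ of slope at least $\theta$, let $z_0$ minimize $x_3(z)+h^{-6}|z|$. Then $x_3(z_0)\le h+1$ and $|z_0|\le2h^7$. Let $D_s$ be the horizontal disk of radius $s$ centered under $z_0$, and let $D=D_{h^5}$. Choose a regular value $a$ of $x_3|_\Sigma$ with
\[
x_3(z_0)-3/h<a<x_3(z_0)-2/h .
\]
By the choice of $z_0$, the part of $\Sigma$ in $\ov D\times(-\infty,a]$ has slope less than $\theta$. This part stays away from $\partial\B(0,h^8)$.

Each component $\Gamma$ of $\Sigma\cap(D\times(-\infty,a))$ is a graph. Indeed, $\Gamma$ is locally a graph and is closed in this open cylinder. So the set of its points with no point of $\Gamma$ directly below them is nonempty, open and closed. Write $\Gamma$ as the graph of a function $f$ over $U\subset D$. Then $f=a$ on the smooth curve $\partial U\cap D$. With $J=\sqrt{1+|\nabla f|^2}\le1.01$, we have
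\begin{equation}\label{graph}
\div(\nabla f/J)=\pm2H\quad\text{on }U .
\end{equation}

Since $|A|\le1$, we have $|\nabla x_3|\geq\theta/4$ on $B(z_0,\theta/4)$. So the level $a$ passes within $12/(\theta h)$ of $z_0$. Taking $\Gamma$ to be the component just below this level near $z_0$, we get
\begin{equation}\label{lower}
\int_{\partial U\cap D_1}\frac{|\nabla f|}J\geq c,\qquad\int_{U\cap D_1}\frac{|\nabla f|^2}J\geq c .
\end{equation}

No circle $\partial D_s$ with $1\le s<h^5$ is contained in $U$. For such a circle would lift to a closed curve in $M$, and the vertical component of~\eqref{flux} would give $|\int_{\partial D_s}\partial_nf/J|=2\pi Hs^2$. Integrating~\eqref{graph} over $U\cap D_s$ and using~\eqref{lower}, we would find $c\le4\pi Hs^2\le4\pi h^{-2}$, which is false for large $h$.

Let $\phi=a-f$ on $U$ and $\phi=0$ on $D\setminus U$. This function is Lipschitz and satisfies $0\le\phi\le2h$. It vanishes somewhere on each of the circles above, so Wirtinger's inequality bounds its $L^2$ norm on $\partial D_s$ by $2s$ times that of its tangential derivative. Put $E(s)=\int_{U\cap D_s}|\nabla\phi|^2/J$. Multiplying~\eqref{graph} by $\phi$ and integrating by parts gives, for almost every $s\in(1,h^5)$,
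\begin{align*}
E(s)&\le\int_{\partial D_s}\phi\,|\partial_n\phi|+2H\int_D\phi\\
&\le s\int_{\partial D_s}|\nabla\phi|^2+\frac{4\pi}h\le1.01\,sE'(s)+\frac{4\pi}h .
\end{align*}
By~\eqref{lower}, $E\geq c$. So for large $h$ we have $E\le2sE'$, and hence $E(s)\geq c\sqrt s$.

On the other hand, multiply~\eqref{graph} by $\chi^2\phi$, where $\chi$ is a standard cutoff function on $D$. This gives the Caccioppoli estimate
\[
E(h^5/2)\le C\sup\phi^2+CH\int_D\phi\le Ch^2 .
\]
Thus $ch^{5/2}\le Ch^2$, which is false for large $h$.
\end{proof}

\begin{proposition}[Local Structure]\label{cell}
There is a universal $k\geq1$ such that the following holds for $\theta\in(0,1/10]$ and $r\geq r_0(\theta)$. Suppose that every point of $B(p,R)$ is $1$-regular, where $R\geq4r^k$, and let $x\in B(p,R/2)$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a cell $W$ for $\ov\B(x,r)$ such that $x\in\partial W$, $\partial W\cap\B(x,2r)\subset B(x,r^k)$, and $W\cap\B(x,2r)$ contains no point of $B(p,R/2)$.
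\item[(ii)] After a rotation, every point of $B(p,R/2)\cap\B(x,2r)$ lies on a graph in $M$, of slope less than $\theta$, over the horizontal disk of radius $3r$ centered under $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k=18k_2$. Choose $\rho\in[r^{17},2r^{17}]$ so that $\partial\B(x,\rho)$ is transverse to $M$ and $\partial M$. Let $\cM$ be the union of the finitely many components of $M\cap\ov\B(x,\rho)$ which meet $B(p,R/2)$. By Corollary~\ref{arc}, they consist of $1$-regular points and have their boundaries on the sphere. The component $\Sigma$ through $x$ lies in $B(x,r^k)$ and separates $\B(x,\rho)$. Let $W$ be its inner side. If $W\cap\B(x,2r)$ misses $\cM$, then (i) holds.

Suppose instead that the union $\cM'$ of the components on the side $W$ meets $\B(x,2r)$. We insert a stable surface between $\Sigma$ and $\cM'$. Let $\B'=\B(x,\rho-1)$. For small $\tau>0$, let $E_1$ and $E_2$ be the sets of points of $\B'$ within distance $\tau$ of $\rth\setminus W$ and of $\cM'$, respectively. Minimize
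\[
\operatorname{Per}(E;\B')+2H\operatorname{Vol}(E)\qquad\text{subject to}\qquad E_1\subset E\subset\B'\setminus E_2 .
\]

Passing to a parallel surface replaces each principal curvature $\kappa_i$, measured in the direction of motion, by $\kappa_i/(1-\tau\kappa_i)$. Since $A\neq0$, this strictly increases the mean curvature. So, with respect to the normals pointing out of these sets, $\partial E_1$ has mean curvature greater than $H$ and $\partial E_2$ has mean curvature greater than $-H$. These are strict barriers: by the divergence theorem, pushing $\partial E$ off either obstacle near a contact point in $\B'$ would lower the functional.

The boundary $\Gamma$ of a minimizer therefore avoids the obstacles. So it is a smooth, stable surface of constant mean curvature $H$, properly embedded in $\B'$ and disjoint from $\cM$. It separates $x$ from $\cM'$, and hence meets $\B(x,2r)$. Take a point of $\Gamma\cap\B(x,2r)$ as the origin, with horizontal tangent plane.

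By Theorem~\ref{stable}, $|A_\Gamma|\le C/\rho$ on $\B(0,\rho/2)$. Put $h=10r$. For large $r$ it follows that $H\le C/\rho\le h^{-12}$, and that $\Gamma$ contains a graph of height at most $Ch^{16}/\rho\le1$ over the horizontal disk of radius $h^8$. Each component of $\cM\cap\ov\B(0,h^8)$ misses this graph, so it lies in $\{x_3>-1\}$ or in $\{x_3<1\}$. By Lemma~\ref{oneside}, $\cM\cap\B(0,10r)$ has slope less than $\theta$. Continuing the local graph through any point of $\cM\cap\B(x,2r)$ now gives (ii).
\end{proof}

\section{The proof of Theorem~\ref{key}.}\label{sec:proof}

With $k$ as in Proposition~\ref{cell}, set
\[
\gamma=\frac1{16k},\qquad r=R^{4\gamma},\qquad\text{so that}\qquad r^k=R^{1/4}.
\]
Suppose that the hypotheses of Theorem~\ref{key} hold and that $\kappa(p)\geq H+\ve$. Note that $H\le1$. From now on the constants may depend on $\ve$, and $R$ is taken large. The number $\eta=\eta(\ve)\in(0,1/10)$ is fixed in Step~1. Together with $\gamma$, it determines $\psi$ and $\Theta$.

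For $\sigma\le R/5$, call a pair $(x,y)$ {\em admissible at level $\sigma$} if:
\begin{itemize}
\item $x,y\in B(p,\sigma)$ and $\Theta(x,y)\le1-2\eta$;
\item near each endpoint, the open segment from $x$ to $y$ lies on the inner side of the sheet of that endpoint;
\item this open segment contains no point of $B(p,R/2-\sigma)$.
\end{itemize}

\medskip\noindent{\bf Step 1: there is an admissible pair at level $1$.}
The point $p$ is not $(2/\ve)$-regular. By Lemma~\ref{close}, it forms no $w_0$-pair with a point of $B(p,R/2)$, where $w_0=(\ve/2)^{k_1}$. So the part of $\B(p,w_0)$ on the inner side of the sheet of $p$ contains no point of $B(p,R/2)$.

Let $y$ be the endpoint of a geodesic of length $\ell<w_0$ leaving $p$ in a principal direction for $\kappa(p)$. A unit speed curve $\Upsilon$ in Euclidean space satisfies
\[
|\Upsilon(\ell)-\Upsilon(0)|^2=\ell^2-\tfrac1{12}|\Upsilon''(0)|^2\ell^4+O(\ell^5).
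\]
At $p$, our geodesic has acceleration of length $\kappa(p)$ in $\rth$, and of length $H$ on the cousin by~\eqref{Y}. Hence
\[
t^2-d^2=\tfrac1{12}\bigl(\kappa(p)^2-H^2\bigr)\ell^4+O(\ell^5),
\]
with a uniform error term. For a small $\ell$ depending only on $\ve$, this gives $d\le(1-2\eta)t$ for some $\eta=\eta(\ve)$. Since $t\le1$, we have $\Theta(p,y)=d/t$.

For such $\ell$, the function defining the sheet of $p$ is also strictly convex along the projection of $[p,y]$, because $\kappa(p)\geq\ve$. So the open segment lies on the inner side, and $(p,y)$ is admissible.

\medskip\noindent{\bf Step 2: every admissible pair has $\Theta\geq cR^{-3}$.}
Suppose that $d$ is smaller than a small constant. Then $y$ is not on the sheet of $x$, since otherwise $\Theta\geq d/d_M>1-2\eta$. The open segment misses both sheets, so it lies in the gap between them, and both normals point into this gap. By~\eqref{gap}, $d\geq cH$. As $H\le1$, this bound also holds when $d$ is not small. Since $t\le R$, we get $\Theta\geq cH/R\geq cR^{-3}$.

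\medskip\noindent{\bf Step 3: improving an admissible pair.}
Let $(x,y)$ be admissible at level $\sigma\le R/8$. We claim that for one of the two values $\Delta=R^{1/4}$ or $\Delta=2r$ there is a pair $(x',y')$, admissible at level $\sigma+\Delta$, with
\begin{equation}\label{rate}
\log\Theta(x',y')\le\log\Theta(x,y)-cR^{\gamma-1}\Delta .
\end{equation}
Observe first that every pair in $B(p,R)$ with $\Theta\le1$ satisfies
\begin{equation}\label{short}
d\le\psi(2R)\le CR^\gamma\le r/10,\qquad H/d\geq R^{-1-3\gamma}.
\end{equation}
Apply Proposition~\ref{cell} at $x$ with $\theta=\eta$.

\smallskip\noindent{\em Case (i).}
The open segment from $x$ to $y$ starts in $W$. It misses $\partial W$, since $B(x,R^{1/4})\subset B(p,R/2-\sigma)$. So it lies in $W$. As $y\in B(p,R/2)$ cannot lie in $W$, the pair $(x,y)$ is a chord of $W$.

Every chord of $W$ has $t\le2R^{1/4}$, so Proposition~\ref{step} applies with $g=R^{-1/2}/4$. The new chord has its endpoints in $B(x,R^{1/4})$, and its open segment misses $B(p,R/2)$. It is therefore admissible at level $\sigma+R^{1/4}$. The value of $\log\Theta$ drops by at least $cR^{-1/2}=cR^{-3/4}\cdot R^{1/4}$, which gives~\eqref{rate}.

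\smallskip\noindent{\em Case (ii).}
Any two of the graphs are disjoint or equal. Two points on the same graph have $\Theta\geq(1+\eta^2)^{-1/2}>1-2\eta$. So $x$ and $y$ lie on different graphs $\Sigma_1$ and $\Sigma_2$. Both graphs lie in $B(p,R/2-\sigma)$, so the open segment misses them. It lies in the region $W$ between them, and both normals point into $W$. Thus $W$ is a cell for $\ov\B(x,r)$, and $(x,y)$ is a chord of it.

By~\eqref{short}, Proposition~\ref{step} applies with $g=R^{-1-3\gamma}$. The new chord again joins the two graphs, say $x'\in\Sigma_1$ and $y'\in\Sigma_2$, and $d_M(x,x'),d_M(y,y')<2r$.

Suppose that its open segment contained a point $z\in B(p,R/2-\sigma-2r)$. Then $z$ would lie on a third graph, between $\Sigma_1$ and $\Sigma_2$. This graph would cross the open segment from $x$ to $y$ at a point within intrinsic distance $2r$ of $z$, contrary to the admissibility of $(x,y)$.

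So $(x',y')$ is admissible at level $\sigma+2r$. The value of $\log\Theta$ drops by at least $cr^2R^{-1-3\gamma}=cR^{\gamma-1}r$, which again gives~\eqref{rate}.

\medskip\noindent{\bf Conclusion.}
Start with the pair from Step~1, and repeat Step~3 until the level first exceeds $R/8$. It is then still less than $R/5$. Summing~\eqref{rate}, we obtain an admissible pair with $\log\Theta\le-cR^\gamma$. For large $R$ this contradicts Step~2. This proves Theorem~\ref{key}, and with it Theorems~\ref{round}, \ref{rest} and~\ref{cest}. \qed

\end{document}
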